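\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[margin=3cm,footskip=1cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\renewcommand{\S}{\mathbb S}
\renewcommand{\i}{\mathrm i}
\newcommand{\e}{\mathrm e}
\renewcommand{\d}{\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\WF}{\operatorname{WF}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Cc}{C^\infty_{\mathrm c}}
\newcommand{\bX}{\mathbf X}
\newcommand{\vB}{\mathcal B}
\newcommand{\vC}{\mathcal C}
\newcommand{\vD}{\mathcal D}
\newcommand{\vF}{\mathcal F}
\newcommand{\vJ}{\mathcal J}
\newcommand{\vM}{\mathcal M}
\newcommand{\vO}{\mathcal O}
\newcommand{\vR}{\mathcal R}
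\newcommand{\vS}{\mathcal S}
\newcommand{\vV}{\mathcal V}
\newcommand{\vW}{\mathcal W}
\newcommand{\vZ}{\mathcal Z}
\DeclarePairedDelimiter\inp\langle\rangle
\DeclarePairedDelimiter\abs\lvert\rvert
\DeclarePairedDelimiter\norm\lVert\rVert
\DeclarePairedDelimiter\set{\{}{\}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remarks}[thm]{Remarks}
\numberwithin{equation}{section}

\title{Wannier's threshold law: the two-electron case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Wannier's threshold law for the Schr\"odinger operator of two
electrons and a fixed nucleus of charge $Z\in\N$, with the exact Coulomb
interactions. As the energy $E$ decreases to the threshold of total break-up,
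the yield of double escape from a localized source $\psi$ equals
$(\vW(\psi)+o(1))E^\gamma$, where
$\gamma=\frac14\big(\sqrt{(100Z-9)/(4Z-1)}-1\big)$. The quadratic form $\vW$
is nonzero in every sector of angular momentum, so the exponent is exact. In
the limit the electrons leave back to back, and they share the energy according
to a law depending only on $Z$. The total cross-section for ionization by
electron impact, divided by $E^\gamma$, also has a finite limit. No condition
on eigenvalues or resonances at the threshold is imposed.
\end{abstract}

\allowdisplaybreaks
\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

The stationary scattering theory of Skibsted \cite{Sk1,Sk2,Sk3} gives a meaning
to the scattering matrix and the restricted wave operators of a many-body
system at each single non-threshold energy. It leaves open how these quantities
behave when the energy approaches a threshold. For three charged particles the
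best known prediction is due to Wannier \cite{Wa}. From classical mechanics and
a statistical hypothesis he deduced in 1953 that the cross-section for
ionization of hydrogen by electron impact vanishes like $E^{1.127}$ at the
threshold of total break-up. We derive this power law from the Schr\"odinger
equation.

\subsection{The two-electron model, results}

Let $Z\in\N$ and $\bX=\R^3\times\R^3$. On $L^2(\bX)$ we consider
\begin{equation*}
 H=p^2+V,\qquad V(x)=-\frac Z{\abs{x_1}}-\frac Z{\abs{x_2}}
 +\frac1{\abs{x_1-x_2}},\qquad p=-\i\nabla,
\end{equation*}
with domain $H^2(\bX)$. In a \emph{two-cluster channel} $\alpha$ one electron
escapes, while the other occupies a hydrogenic eigenstate $u^\alpha$ with
eigenvalue $\lambda^\alpha=-Z^2/(4n^2)$. In the \emph{break-up channel}
$\alpha=0$ both electrons escape. Its threshold $\lambda^0=0$ is the limit of
the two-cluster thresholds, and infinitely many channels are open there.

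Let $L^2_s=\inp x^{-s}L^2(\bX)$. For $E>0$ and $s>1/2$ we denote by
$\Gamma_0(E):L^2_s\to L^2(\S^5)$ the outgoing restricted wave operator of the
break-up channel, and by $S_{0\alpha}(E):L^2(\S^2)\to L^2(\S^5)$ the entry of
the scattering matrix leading from $\alpha$ to break-up (see Theorem
\ref{thm:Sk}). Thus $\Gamma_0(E)\psi$ is the amplitude of the six-dimensional
spherical wave in $(H-E-\i0)^{-1}\psi$. The \emph{Wannier exponent} is
\begin{equation*}
 \gamma=\frac14\Big(\sqrt{\frac{100Z-9}{4Z-1}}-1\Big).
\end{equation*}
It is approximately $1.127$ for $Z=1$ and $1.056$ for $Z=2$. Rotations of
$\R^3$ act on both electrons, and $L$ denotes the total angular momentum.

\begin{thm}\label{thm:main}
There exist $s>1/2$, $C>0$ and a bounded non-negative quadratic form $\vW$ on
$L^2_s$ with the following properties.
\begin{enumerate}[1)]
\item\label{it:law} For all $\psi\in L^2_s$ and $E\in(0,1]$ we have
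$\norm{\Gamma_0(E)\psi}^2\le CE^\gamma\norm\psi^2_{L^2_s}$, and
\begin{equation*}
 \lim_{E\to0_+}E^{-\gamma}\norm{\Gamma_0(E)\psi}^2=\vW(\psi).
\end{equation*}
\item\label{it:nonzero} For every integer $l\ge0$ there exists
$\psi\in\Cc(\bX)$ with $L^2\psi=l(l+1)\psi$ and $\vW(\psi)>0$. For $l=1$ it can
be taken odd, and symmetric under exchange of the electrons.
\item\label{it:share} There is a probability measure $\mathsf P_Z$ on $\S^5$,
depending only on $Z$ and concentrated on
$\set{(k_1\omega,-k_2\omega)\mid k_1,k_2>0,\ \omega\in\S^2}$, such that for all
$\psi\in L^2_s$ and all rotation invariant $\varphi\in C(\S^5)$
\begin{equation*}
 \lim_{E\to0_+}E^{-\gamma}\int_{\S^5}\varphi\,\abs{\Gamma_0(E)\psi}^2
 =\vW(\psi)\int\varphi\,\d\mathsf P_Z.
\end{equation*}
\end{enumerate}
\end{thm}

In particular the squared operator norm of $\Gamma_0(E)$ on $L^2_s$ lies
between two positive multiples of $E^\gamma$ for small $E$. If $\phi$ is a
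discrete eigenstate of $H$ and $\mathbf e\in\R^3$, then
$\psi=\mathbf e\cdot(x_1+x_2)\phi$ decays exponentially, and
$\norm{\Gamma_0(E)\psi}^2$ is, up to a smooth positive factor, the dipole
cross-section for double photoionization. For the ground state of helium this
$\psi$ has the symmetry mentioned last in \ref{it:nonzero}.

The total cross-section for ionization of the state $u^\alpha$ by electron
impact, averaged over the incident direction, is given in terms of the
Hilbert--Schmidt norm by
\begin{equation*}
 \sigma^{\rm ion}_\alpha(E)=\pi(E-\lambda^\alpha)^{-1}
 \norm{S_{0\alpha}(E)}^2_{\rm HS}.
\end{equation*}

\begin{thm}\label{thm:impact}
For every two-cluster channel $\alpha$ the cross-section
$\sigma^{\rm ion}_\alpha(E)$ is finite for $0<E\le1$, and
$E^{-\gamma}\sigma^{\rm ion}_\alpha(E)$ has a finite limit as $E\to0_+$.
\end{thm}

\begin{remarks}
\begin{enumerate}[i)]
\item By Theorem \ref{thm:main} the coefficient $\vW(\psi)$ is positive for all
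$\psi$ outside a closed subspace of infinite codimension. We do not prove its
positivity for a prescribed source, nor the positivity of the limit in Theorem
\ref{thm:impact}. These numbers depend on the wave function at distances of
order one. We also give no rate of convergence.
\item The measure $\mathsf P_Z$ is computed from classical collinear orbits, see
Subsection \ref{subsec:escape}. The form $\vW$ is computed from the outgoing
solution at zero energy, see \eqref{eq:c} and \eqref{eq:W}.
\end{enumerate}
\end{remarks}

\subsection{Relation to earlier work, plan of the paper}

Wannier's argument runs as follows. At small energy both electrons escape only
if they stay for a long time near the \emph{ridge} $x_1=-x_2$. This motion is
unstable: the relative asymmetry of the two radii grows like
$\kappa\abs x^\gamma$, where $\kappa$ labels the orbit. Double escape occurs
for $\kappa$ in an interval of length proportional to $E^\gamma$. The law
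follows if the flux leaving the nucleus has a continuous density in $\kappa$,
and this is the statistical hypothesis.

Peterkop \cite{Pe} and Rau \cite{Ra1} recovered the exponent from approximate
solutions of the Schr\"odinger equation near the ridge, see also the review
\cite{Ra2}. Experimental tests include \cite{CR,KSA}. These derivations do not
control the wave function away from the ridge, and their conclusion has been
disputed. For $Z=1$ Temkin \cite{Te} argued that the region
$\abs{x_1}\ll\abs{x_2}$ dominates and gives a modulated law of size
$E(\ln E)^{-2}$. Since $\gamma>1$, our theorems exclude such asymptotics for
$H$, as well as a linear law. We know of no earlier mathematical proof of
Wannier's law, or of the corresponding upper bound.

On the mathematical side, stationary completeness at all non-threshold energies
is proved in \cite{Sk3} for $N$-body short-range systems and in \cite{Sk2} for
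$3$-body long-range systems. Scattering at a threshold is treated in \cite{DS}
for one-body long-range potentials and in \cite{SW} for two-cluster thresholds
of $N$-body systems. The threshold studied here is not of these types.

We use several known tools. The classical flow is blown up at the triple
collision as in McGehee \cite{Mc}; for two-electron atoms see \cite{CLT}.
Binary collisions are regularized as in \cite{KS,AZ}, a method brought into
semiclassical analysis in \cite{GK}. After the blow-up the ridge resembles a
saddle point of a potential of order zero. Herbst and Skibsted \cite{HS} showed
that no quantum state stays in an unstable classical channel. Hassell, Melrose
and Vasy \cite{HMV} analysed solutions near such saddle points by proving
iterated regularity under a module of test operators, and Section
\ref{sec:ridge} is modelled on this idea. The resolvent bounds come from complex
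dilation \cite{BC} and Mourre's quadratic estimate \cite{Mo}; a related approach
to bounds at zero energy is that of weakly conjugate operators, see \cite{Ri}.
At large distances we use a convex function of the type introduced by Yafaev
\cite{Ya}, cf.\ \cite[Section 3]{Sk3}.

The main difficulty is that the flux of double escape is of order $E^\gamma$,
while the total flux is of order one. All errors must therefore be estimated in
terms of the small part of the solution, uniformly in $E$ and through the
Coulomb singularities.

Section \ref{sec:prelim} contains notation and the needed facts on the
resolvent. In Section \ref{sec:classical} we study the classical orbits emerging
from a triple collision. In Section \ref{sec:WF} we show that, for
$1\ll\abs x\lesssim1/E$ and apart from tightly bound channels, outgoing
solutions concentrate on these orbits. Section \ref{sec:ridge} provides the
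substitute for Wannier's hypothesis. In Section \ref{sec:proof} we follow the
flux from $\abs x\sim1/E$ to infinity and prove Theorem \ref{thm:main}
\ref{it:law} and \ref{it:share}. Part \ref{it:nonzero} is proved in Section
\ref{sec:nonzero}, and Theorem \ref{thm:impact} in Section \ref{sec:impact}.
Appendix \ref{sec:app} contains the proof of the resolvent bounds.

\section{Preliminaries}\label{sec:prelim}

\subsection{Coordinates and notation}

The \emph{collision planes} are $\set{x_1=0}$, $\set{x_2=0}$ and
$\set{x_1=x_2}$. We write $r=\abs x$, $\hat x=x/r$, $r_j=\abs{x_j}$,
$\omega_j=x_j/r_j$ and
\begin{gather*}
 r_1=r\cos(\tfrac\pi4+y),\qquad r_2=r\sin(\tfrac\pi4+y),\qquad
 q=(r_1r_2)^{1/2},\\
 z=\omega_1+\omega_2,\qquad\tau=\abs z^2,\qquad t=\ln r,\qquad h=r^{-1/2},
 \qquad\epsilon=Er.
\end{gather*}
The ridge is $\set{y=0,\,z=0}$. Since $\abs{x_1-x_2}^2=(r_1+r_2)^2-r_1r_2\tau$,
we have $V=W(y,\tau)/r$, where $W$ is even in $y$, $\partial_\tau W>0$ and
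\begin{equation}\label{eq:Wexp}
 W=-v_0^2-\frac{12Z-1}{2\sqrt2}\,y^2+\frac\tau{8\sqrt2}+\vO(y^4+\tau^2);
 \qquad v_0=\Big(\frac{4Z-1}{\sqrt2}\Big)^{1/2}.
\end{equation}
The volume element is $\d x=r^2q^4\,\d t\,\d y\,\d\omega_1\d\omega_2$. With
$D=-\i\partial$ and $c_j(y)=r^2/r_j^2$,
\begin{equation}\label{eq:polar}
 r^2q^2(H-E)q^{-2}=\vD+h^{-2}(W-\epsilon);\quad
 \vD=D_t^2+D_y^2-c_1\Delta_{\omega_1}-c_2\Delta_{\omega_2}.
\end{equation}

Besides $\gamma$ we need a second exponent $\varsigma$. They solve
\begin{equation}\label{eq:roots}
 \gamma^2+\frac\gamma2=\frac{12Z-1}{2(4Z-1)},\qquad
 \varsigma^2-\varsigma+\frac2{4Z-1}=0.
\end{equation}
For $Z\le2$ we let $\varsigma$ be the root with $\Im\varsigma<0$, and for
$Z\ge3$ the smaller of the two real roots. Put $\sigma=\Re\varsigma$, and let
$J$ be the largest integer with $2J\sigma<1$. If $Z\le2$, then $\sigma=1/2$ and
$J=0$. If $Z\ge3$, then $\sigma\in(0,1/2)$ is irrational, because
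$(4Z-5)^2-16$ is not a square, and so $2(J+1)\sigma>1$.

We fix smooth monotone functions $\chi_\pm\ge0$ with $\chi_+^2+\chi_-^2=1$,
$\chi_-=1$ on $(-\infty,1]$, $\chi_-=0$ on $[2,\infty)$ and
$(-\chi_-\chi_-')^{1/2}$ smooth. We write $H^k_s=\inp x^{-s}H^k$,
$L^2_\infty=\bigcap_sL^2_s$, $\inp T_u=\inp{u,Tu}$ and $\Re T=(T+T^*)/2$. The
space $\vB^*$ consists of the functions for which
$\Lambda^{-1}\int_{r<\Lambda}\abs u^2$ is bounded for $\Lambda\ge1$, and
$\vB_0^*$ of those for which it tends to zero.

\subsection{Stationary scattering theory}

For a two-cluster channel let $x_a\in\R^3$ be the position of the escaping
electron and $d_a=3$. The states $u^\alpha$ run through an orthonormal basis of
each eigenspace. For $\alpha=0$ let $x_a=x$, $d_a=6$ and $u^\alpha=1$. With
$k_\alpha=(E-\lambda^\alpha)^{1/2}$ and $g\in L^2(\S^{d_a-1})$ the
\emph{quasi-modes} of \cite{Sk1} have the form
\begin{equation*}
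 v^\pm_\alpha[g]=C^\pm_\alpha\,u^\alpha\otimes\chi_+(\abs{x_a})
 \abs{x_a}^{(1-d_a)/2}\e^{\pm\i K_\alpha(x_a)}g(\pm\hat x_a),\qquad
 \abs{C_\alpha^\pm}^2=(4\pi k_\alpha)^{-1}.
\end{equation*}
Here $K_\alpha$ is an eikonal phase for the intercluster potential, and
$K_\alpha-k_\alpha\abs{x_a}$ is a real symbol of order less than one. For
two-cluster channels we take it radial. Quasi-modes of different channels are
asymptotically orthogonal.

\begin{thm}[\cite{Sk1,Sk2}]\label{thm:Sk}
Let $E>0$ and $s>1/2$.
\begin{enumerate}[1)]
\item\label{it:asym} $R(E+\i0)=(H-E-\i0)^{-1}$ is bounded from $L^2_s$ to
$\vB^*$, locally uniformly in $E$. For $\psi\in L^2_s$ the outgoing restricted
wave operators obey
$\sum_\alpha\norm{\Gamma_\alpha(E)\psi}^2=\pi^{-1}\Im\inp{R(E+\i0)}_\psi$ and
\begin{equation*}
 R(E+\i0)\psi=2\pi\i\sum_\alpha v^+_\alpha[\Gamma_\alpha(E)\psi]
 \quad\text{in }\vB^*/\vB^*_0.
\end{equation*}
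\item\label{it:uniq} Suppose $u\in\vB^*\cap H^2_{\rm loc}$, $(H-E)u=0$ and
$u=v^-_\alpha[g]+\sum_\beta v^+_\beta[g_\beta]$ in $\vB^*/\vB_0^*$, where
$\sum_\beta\norm{g_\beta}^2<\infty$. Then $g_\beta=S_{\beta\alpha}(E)g$.
\end{enumerate}
\end{thm}

This is proved in \cite{Sk1} for the stationary complete energies, which have
full measure; the statements are collected in \cite[Section 4]{Sk3}. We use
\cite{Sk2} only to know that every $E>0$ is stationary complete for $H$.
Without it our limits hold along a set of full measure.

\subsection{The resolvent at the threshold}

Let $A=\Re(x\cdot p)$ and $\Pi_j=1_{[j,j+1)}(A)$, $j\in\mathbb Z$. A family of
vectors $f\in\bigcup_M\inp A^ML^2$ is called \emph{outgoing} (with exponent
$k$) if, uniformly over the family, $\norm{\Pi_jf}=\vO(\inp j^k)$ for all $j$
and $\norm{\Pi_jf}=\vO(\abs j^{-\infty})$ for $j\to-\infty$. Let
\begin{equation*}
 \vS=\set{\psi\mid H^k\psi\in L^2_\infty\text{ for all }k\ge0}.
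\end{equation*}
This space is invariant under $L$. It contains $f(H)L^2_\infty$ for
$f\in\Cc(\R)$, and the test functions supported away from the collision planes.

\begin{proposition}\label{prop:res}
\begin{enumerate}[1)]
\item\label{it:r1} If $\psi\in\vS$, then $A^k\psi\in L^2_\infty$ for all $k$.
In particular $q\psi$ is outgoing with exponent $0$.
\item\label{it:r2} Consider a family of vectors $\psi\in\vS$, bounded in some
$L^2_{-s_0}$, for which $\set{q\psi}$ is outgoing with exponent $k$. There is
$s=s(s_0,k)$ such that $u_E=R(E+\i0)\psi$ exists as a weak limit in $H^2_{-s}$
for all $E\in[0,1]$, and is weakly continuous in $E$. The family of all these
$u_E$ is bounded in $H^2_{-s}$, and $\set{q^{-1}u_E}$ is outgoing.
\item\label{it:r3} If $\psi\in\vS$ and $0<E\le1$, then
$\norm{R(E+\i0)\psi}_{H^2_{-1}}\le C_\psi/E$.
\end{enumerate}
\end{proposition}

\section{Ejection orbits}\label{sec:classical}

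\subsection{The regularized flow}

Let $\mathsf K:\C^2=\R^4\to\R^3$ be the quadratic Hopf map. It obeys
$\abs{\mathsf K(\zeta)}=\abs\zeta^2$ and
$\Delta(f\circ\mathsf K)=4\abs\zeta^2(\Delta f)\circ\mathsf K$. Substitute
$x_j=\mathsf K(\zeta_j)$, let
$\widetilde\bX=\set{\zeta\in\R^8\mid x_1\ne x_2}$, and let $\nu$ be dual to
$\zeta$. Then $q^2(\xi^2+V-E)$ becomes the smooth function
\begin{equation}\label{eq:KS}
 \widetilde H=\tfrac14r_2\abs{\nu_1}^2+\tfrac14r_1\abs{\nu_2}^2-Z(r_1+r_2)
 +r_1r_2\big(\abs{x_1-x_2}^{-1}-E\big)
\end{equation}
on $T^*\widetilde\bX$. It is invariant under
$\mathsf G=U(1)\times U(1)\times SU(2)$, where $SU(2)$ covers the rotations. By
an \emph{orbit of energy} $E$ we mean a maximal integral curve of
$\widetilde H$ on which $\widetilde H$ and the moment map of $\mathsf G$
vanish, or the projection of such a curve. The projection solves Hamilton's
equations for $\xi^2+V$, with energy $E$ and zero angular momentum, continued
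through collisions with the nucleus. These collisions are isolated, since
$\nu_j\ne0$ when $\zeta_j=0$. We denote the physical time by $s$, and its
derivative by a dot; $\d s$ is $q^2$ times the time element of $\widetilde H$.

The variables $\hat x$, $\epsilon$, $v=r^{1/2}\hat x\cdot\xi$ and
$\mu=r^{1/2}(\xi-(\hat x\cdot\xi)\hat x)$ are invariant under the scaling
$(x,\xi,E)\mapsto(\lambda x,\lambda^{-1/2}\xi,E/\lambda)$. They obey
\begin{equation}\label{eq:v}
 v^2+\mu^2+W=\epsilon,\qquad\dot v=r^{-3/2}(\mu^2+\epsilon).
\end{equation}
Where $v>0$ we can use $t$ as time. Then $\d s/\d t=r^{3/2}/(2v)$ and, with
covariant derivatives on $\S^5$,
\begin{equation}\label{eq:McG}
 \frac{\d\hat x}{\d t}=\frac\mu v,\qquad
 \frac{\nabla\mu}{\d t}=-\frac\mu2-\frac{\nabla W}{2v},\qquad
 \frac{\d\epsilon}{\d t}=\epsilon.
\end{equation}
The set $\vR=\set{y=0,\,z=0,\,\mu=0,\,\epsilon=0,\,v=v_0}$ is a two-sphere of
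equilibria. An \emph{ejection orbit} is an orbit of energy $E\ge0$ whose scale
invariant variables tend to $\vR$ in the backward direction.

\begin{lemma}\label{lem:eject}
\begin{enumerate}[1)]
\item\label{it:e1} An orbit of energy $E\ge0$ on which $v\ge0$ at all
sufficiently early times is an ejection orbit.
\item\label{it:e2} Ejection orbits are collinear: $x_1=r_1\omega$ and
$x_2=-r_2\omega$ for a fixed $\omega\in\S^2$. There exist $\delta_0>0$ and a
smooth function
$\Phi_0(y,\epsilon)=2v_0+\frac12\gamma v_0y^2+\vO(y^4+\epsilon)$, even in $y$,
such that the points of ejection orbits with $\abs y,\epsilon<\delta_0$ are
exactly those with $z=0$ and $\xi=\nabla(h^{-1}\Phi_0)$. At these points
\begin{equation}\label{eq:b}
 \d y/\d t=b(y,\epsilon),\quad\text{where }b(0,\epsilon)=0\text{ and }
 \partial_yb=\gamma+\vO(y^2+\epsilon).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
{\bf I} (critical points). At a critical point of $W$ on $\S^5$ we have
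$\tau\in\set{0,4}$, since $\partial_\tau W>0$. If also $W\le0$, then
$\partial_{r_j}V=Cr_j$ for $j=1,2$ with $C=-V/r^2\ge0$. For $r_1<r_2$ this
contradicts
$\partial_{r_1}V-\partial_{r_2}V\ge Zr_1^{-2}-Zr_2^{-2}>0$. Hence the critical
points with $W\le0$ lie on the ridge.

{\bf II} (compactness). Under the hypothesis of \ref{it:e1}, both $v$ and
$\epsilon$ are non-negative and non-increasing in the backward direction. After
scaling to $r=1$ the backward orbit stays in a compact subset of
$T^*\widetilde\bX$. To see this suppose $r_2\ge r_1$. The equation
$\widetilde H=0$ bounds $\nu_1$ and keeps $x_1-x_2$ away from zero. The moment
map of $SU(2)$, which acts transitively on $\S^3$, then bounds the part of
$\nu_2$ orthogonal to $\zeta_2$, and $v=\zeta\cdot\nu/2$ bounds the rest.

The Hamilton field of $\widetilde H$, multiplied by $r^{-1/2}$, is scale
invariant. By compactness the scaled backward orbit is complete and has a
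nonempty invariant limit set, on which $v$ is a non-negative constant. By
\eqref{eq:v}, $\mu=0$ and $\epsilon=0$ on this set, away from the isolated
collisions. So there $\hat x$ is a critical point with $W=-v^2$, and Step I
gives \ref{it:e1}.

{\bf III} (the unstable manifold). By \eqref{eq:McG}, an eigenvalue $W''$ of
the Hessian of $W$ gives two eigenvalues $\lambda$ of the linearization at
$\vR$, the roots of $\lambda^2+\lambda/2+W''/(2v_0^2)=0$. The variables $y$ and
$z/2$ are orthonormal transversal coordinates at the ridge. By \eqref{eq:Wexp}
and \eqref{eq:roots} we find $\gamma$ and $-\gamma-1/2$ for $y$, then
$-\varsigma/2$ and $-(1-\varsigma)/2$ for each of the two components of $z$,
and $0$ and $-1/2$ for each of the two directions along the ridge. The variable
$\epsilon$ contributes $1$.

Hence $\vR$ is normally hyperbolic, and every ejection orbit lies in the
two-dimensional strong unstable manifold of a point of $\vR$
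\cite[Theorem 4.1]{HPS}. By uniqueness this is the unstable manifold of the
invariant collinear system. Locally it is a smooth graph on which the
$y$-component of $\mu$ equals $M(y,\epsilon)$, where $M$ is odd in $y$ and
$\partial_yM(0,0)=\gamma v_0$. This gives \eqref{eq:b} with $b=M/v$. For fixed
$E$ the graph is an invariant surface in the three-dimensional collinear energy
shell, so it is Lagrangian. Thus $\e^{t/2}(v\,\d t+M\,\d y)$ is closed. It
equals $\d(\e^{t/2}\Phi_0)$ with
$\Phi_0=\int_{-\infty}^0\e^{t'/2}v(y,\epsilon\e^{t'})\,\d t'$.

An orbit leaving the local graph has $v\ge v_0+\eta$ from then on, for a fixed
$\eta>0$, by \eqref{eq:v} and compactness. Since $v^2\le\epsilon-W(y,0)$, it
does not return to $\abs y,\epsilon<\delta_0$ if $\delta_0$ is small.
\end{proof}

By \eqref{eq:b} the ejection orbits of a given energy are labelled by $\omega$
and by $\kappa=\lim_{t\to-\infty}\e^{-\gamma t}y\in\R$, and on the local graph
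\begin{equation}\label{eq:jac}
 \partial_\kappa y(t,\kappa)=\exp\Big(\gamma t+\int_{-\infty}^t
 (\partial_yb-\gamma)\,\d t'\Big)=\e^{\gamma t}\big(1+\vO(y^2+\epsilon)\big).
\end{equation}
The scaling $x\mapsto\lambda x$ takes $(E,\kappa)$ to
$(E/\lambda,\lambda^{-\gamma}\kappa)$.

\subsection{Double escape}\label{subsec:escape}

\begin{lemma}\label{lem:fate}
Let $E=1$. Along every ejection orbit $r$ and $\max(r_1,r_2)$ increase to
infinity. There exists $\kappa_*\in(0,\infty)$ such that:
\begin{enumerate}[1)]
\item If $\abs\kappa<\kappa_*$, there are no collisions and $\xi$ converges to a
unit vector $\xi^\infty=(k_1\omega,-k_2\omega)$ with $k_1,k_2>0$.
\item\label{it:bound} If $\abs\kappa>\kappa_*$, the inner electron stays bounded
and the radial momentum of the outer one converges to a number $k(\kappa)>1$.
As $\abs\kappa\to\infty$, the inner radius tends to zero and the outer momentum
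to infinity, uniformly on the part of the orbit where $r\ge1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By symmetry we take $\kappa\ge0$. We let $s=0$ at the ejection. The radial
momenta $\xi_j$ obey
\begin{equation*}
 \dot r_j=2\xi_j,\qquad\dot\xi_j=-Zr_j^{-2}+(r_1+r_2)^{-2}<0.
\end{equation*}

{\bf I} (comparison, for any $E\ge0$). For two orbits with $\kappa<\kappa'$ put
$d_1=r_1-r_1'$ and $d_2=r_2'-r_2$, at equal times. Since $v$ is even in $y$, the
formula for $\d s/\d t$ gives $r'/r=1+\vO(r^{2\gamma})$ as $s\to0$. Hence
$d_j\sim2^{-1/2}(\kappa'-\kappa)r^{1+\gamma}>0$ for small $s$. The force
$\dot\xi_j$ increases strictly with $r_j$ and decreases strictly with the other
radius. So $\ddot d_j>0$ while $d_1,d_2>0$. Therefore $d_j$ and $\dot d_j$ are
positive and increasing up to the first collision on either orbit.

For $\kappa=0$ we have $r_1=r_2$, and $\xi_1=\xi_2$ decreases to $(E/2)^{1/2}$.
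By comparison, for $\kappa>0$ and up to the first collision, $r_2>r_1$,
$\xi_2>(E/2)^{1/2}$, and $\xi_2-\xi_1$ is positive and increasing.

{\bf II} (orbits with a turning point). Let $E=1$ and $E_j=\xi_j^2-Z/r_j$.
Suppose $\xi_1$ has a first zero $s_0$, and put $\ell=r_1(s_0)$. Energy
conservation gives $E_2(s_0)\ge1+1/(2\ell)$. Since
$\dot E_2=\dot r_2(r_1+r_2)^{-2}$, we have $\xi_2>1$ for $s\ge s_0$, and $E_2$
increases to a finite limit $k(\kappa)^2>1$. Moreover
$E_1<1-E_2\le-1/(2\ell)$, so $r_1\le2Z\ell$. The first electron cannot catch up
with the second, because $E_1<E_2$ would give $\abs{\xi_1}<\xi_2$ at such a
time.

{\bf III} (escaping orbits). Call $\kappa$ escaping if $\xi_1>0$ at all times.
Then the $\xi_j$ decrease to limits $k_j\ge0$. Also $r_1\to\infty$, since
otherwise $\dot\xi_1$ has a negative limit. Hence $k_1^2+k_2^2=E$. By Step I the
escaping labels form an interval containing $0$, on which $k_1$ is strictly
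decreasing. Let $\kappa_*$ be its endpoint for $E=1$.

If $\xi_1>0$ and $E_1>0$ at some time before any collision, then $E_1$ keeps
increasing and the orbit is escaping. This open condition holds for $\kappa=0$
at large times, so $\kappa_*>0$. The orbit with $(E,\kappa)=(0,1)$ is not
escaping, since $k_1=k_2=0$ would contradict Step I. The zero of $\xi_1$ is
simple, so it persists for $(E,1)$ with $E$ small. By scaling, the orbits with
$E=1$ and $\kappa$ large have a turning point with
$r(s_0)=\vO(\kappa^{-1/\gamma})$. Thus $\kappa_*<\infty$, and Step II gives
\ref{it:bound}.
\end{proof}

We define $\mathsf P_Z$ as the distribution of $\xi^\infty$ when
$(\kappa,\omega)$ is uniformly distributed in $(-\kappa_*,\kappa_*)\times\S^2$.

\subsection{A phase function}

For $Z\ge3$ the phase $h^{-1}\Phi_0$ needs a correction away from $z=0$.

\begin{lemma}\label{lem:phase}
After decreasing $\delta_0$ there is a smooth
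$\Phi=\sum_{k=0}^J\Phi_k(y,\epsilon)\tau^k$, even in $y$, such that
\begin{equation*}
 U:=(\tfrac12\Phi+\epsilon\Phi_\epsilon)^2+\Phi_y^2
 +(c_1+c_2)\tau(4-\tau)\Phi_\tau^2+W-\epsilon=\vO(\tau^{J+1}).
\end{equation*}
The number $\phi=\Phi_\tau(0,0,0)$ is $0$ for $Z\le2$ and $-\sigma v_0/16$ for
$Z\ge3$.
\end{lemma}

\begin{proof}
The coefficient of $\tau^0$ vanishes by \eqref{eq:v}, which settles the case
$Z\le2$. For $1\le k\le J$ the vanishing of the coefficient of $\tau^k$ is an
equation
\begin{equation*}
 (\epsilon\partial_\epsilon+b\partial_y)\Phi_k=F_k(y,\epsilon,\Phi_k),
\end{equation*}
where $F_k$ is determined by $\Phi_0,\dots,\Phi_{k-1}$. We have
$-2v_0F_1(0,0,X)=16X^2+v_0X+1/(8\sqrt2)$. By \eqref{eq:roots}, $F_1(0,0,\cdot)$
vanishes at $X=-\sigma v_0/16$, with derivative $\sigma-1/2$. For $k\ge2$ the
function $F_k(0,0,\cdot)$ is affine with slope $k\sigma-1/2$. In each case the
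system $(\epsilon',y',X')=(\epsilon,b,F_k)$ has a hyperbolic equilibrium with
the $X$-axis as stable subspace. Its unstable manifold is a smooth graph
$X=\Phi_k(y,\epsilon)$, which is even in $y$ by uniqueness.
\end{proof}

We put $S=h^{-1}\Phi$. From now on $v$ also denotes the function
$h\partial_tS=\frac12\Phi+\epsilon\Phi_\epsilon$. At $\tau=0$ it agrees with
the previous $v$ on the local graph, and there $b=\Phi_y/v$.

\section{A phase-space localization}\label{sec:WF}

We treat two kinds of sources at once. The second kind is needed only in
Section \ref{sec:nonzero}. A \emph{ridge amplitude} is a smooth function $g$
supported in $\set{t\ge1,\,\abs y\le\delta_0/2,\,\tau\le1}$ such that for all
$k,l,N$
\begin{equation}\label{eq:ampl}
 \abs{\partial_{t,y}^k\nabla_{\omega_1,\omega_2}^lg}\le
 C_{klN}\,h^{\gamma-\sigma-l\sigma}\big(1+\abs z/h^\sigma\big)^{-N}.
\end{equation}

\begin{defn}\label{def:adm}
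A family of pairs $(E,u)$, $E\in[0,1]$, is \emph{admissible} if:
\begin{enumerate}[i)]
\item\label{it:a1} There is $s$ such that, for every polynomial $T$ in the
components of $L$, the family $\set{Tu}$ is bounded in $H^2_{-s}$.
\item\label{it:a2} $\set{q^{-1}u}$ is outgoing.
\item\label{it:a3} Either $(H-E)u$ is a fixed element of $\vS$, or $E=0$ and
$Hu=q^{-2}h^{7/2}\e^{\i S}g$ with ridge amplitudes $g$ obeying \eqref{eq:ampl}
uniformly.
\end{enumerate}
\end{defn}

By Proposition \ref{prop:res} the family $(E,R(E+\i0)\psi)_{E\in[0,1]}$ is
admissible for each $\psi\in\vS$.

We use the semiclassical calculus with a parameter $\hbar$, see
\cite[Appendix E]{DZ}. Wave front sets are subsets of the fibrewise compactified
cotangent bundle. They are defined by $\vO(\hbar^\infty)$ bounds in $L^2$, which
makes a difference only at fibre infinity.

We also need functions $F(Y)$, where $F'\in\Cc(\R)$ and $Y$ is a symmetric
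semiclassical differential operator of first order with a non-vanishing vector
field. By Fourier inversion $F(Y)$ is a convolution along the flow, with a
kernel which is $\vO(\hbar^\infty)$ and rapidly decreasing away from flow time
zero. So $F(Y)$ is pseudolocal, and in a flow box it is conjugate to a Fourier
multiplier $F(\hbar D_1)$. Consequently it is microlocally a pseudodifferential
operator, with the expected principal symbol, near every finite point and near
every point at fibre infinity where $Y$ is elliptic.

For a function $u$ on $\bX$ let
$\tilde u=u\circ(\mathsf K\times\mathsf K)$. The norm of $\tilde u$ in
$L^2(\R^8)$ is a constant times $\norm{q^{-1}u}$. Let $\Sigma_1$ be the subset
of fibre infinity given by $\zeta_1=0$, $\nu_1=0$, $\nu_2\in\R_+\zeta_2$, and
define $\Sigma_2$ symmetrically.

\begin{proposition}\label{prop:WF}
Consider a sequence $(E,u)$ from an admissible family and a sequence
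$\hbar\to0$ such that $E/\hbar^2\to\bar E<\infty$. Let
$u^\hbar=u(\cdot/\hbar^2)$. Then $u^\hbar=\vO(\hbar^\infty)$ in $H^1$ near each
point with $x_1=x_2\ne0$. Over $\widetilde\bX$, every finite point of
$\WF(\tilde u^\hbar)$ lies on an ejection orbit of energy $\bar E$, and the part
at fibre infinity lies in $\Sigma_1\cup\Sigma_2$.
\end{proposition}

\begin{proof}
Let $P=\hbar^2p^2+V-E/\hbar^2$. The functions $u^\hbar$ are polynomially
bounded in $H^2_{\rm loc}$. Away from the origin $Pu^\hbar$ is
$\vO(\hbar^\infty)$ for sources of the first kind. For those of the second kind
it is supported away from the collision planes, and by \eqref{eq:ampl} and
Lemma \ref{lem:eject} \ref{it:e2} its wave front set consists of finite points
on ejection orbits.

Near a point with $x_1=x_2\ne0$ we have $V-E/\hbar^2\ge1$. For a cutoff $\theta$
supported there,
$\norm{\theta u^\hbar}^2+\norm{\hbar p\,\theta u^\hbar}^2\le
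\hbar^2\norm{\abs{\nabla\theta}u^\hbar}^2+\vO(\hbar^\infty)$. Iteration gives
the first assertion.

The operator $q^2P$ lifts to a symmetric differential operator $\widetilde P$
on $\widetilde\bX$ with smooth coefficients and symbol \eqref{eq:KS}. The lifted
equation holds across $\zeta_j=0$, as one sees by approximating in $H^2$ with
smooth functions. Three facts restrict $\WF(\tilde u^\hbar)$, also at fibre
infinity.

First, it lies in the characteristic set of $\widetilde P$. Second, if $Y$ is a
generator of $\mathsf G$, then $(\hbar Y)^k\tilde u^\hbar=\vO(\hbar^{k-N})$
locally, with $N$ independent of $k$, by Definition \ref{def:adm} \ref{it:a1}.
So the moment map vanishes on the wave front set. Third, $qAq^{-1}$ lifts to
$\frac12\Re(\zeta\cdot D_\zeta)$, and by Definition \ref{def:adm} \ref{it:a2} we
have $F(\hbar A)q^{-1}u^\hbar=\vO(\hbar^\infty)$ for bounded $F$ supported in
$(-\infty,0)$. So $\zeta\cdot\nu\ge0$ on the wave front set.

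At fibre infinity the first fact says that $\zeta_j=0$ and $\nu_j=0$ for one
$j$, and the other two then give $\Sigma_j$. Suppose a finite point of the wave
front set is not on an ejection orbit. Its orbit then avoids the wave front set
of the source, so it lies in $\WF(\tilde u^\hbar)$ by propagation of
singularities. Hence $v\ge0$ on it, which contradicts Lemma \ref{lem:eject}
\ref{it:e1}.
\end{proof}

\section{Ridge analysis}\label{sec:ridge}

In this section we fix an admissible family, and all bounds are uniform over it.
We work in
\begin{equation*}
 \Omega_\delta=\set{t>0,\ \abs y<\delta,\ \epsilon<\delta}\times\S^2\times\S^2,
 \qquad\delta<\delta_0,
\end{equation*}
with the measure $\d t\,\d y\,\d\omega_1\d\omega_2$. Here $h=\e^{-t/2}$ is a
function, which acts as a semiclassical parameter on each unit interval of $t$.
Let
\begin{equation*}
 w=\chi_-(\tau)\,q^2h^{-1/2}\e^{-\i S}u.
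\end{equation*}
We regard $\pi_j=-\i\nabla_{\omega_j}$ as a vector with three components and
put $\pi_\pm=\pi_1\pm\pi_2$. By \eqref{eq:polar},
\begin{equation}\label{eq:conj}
 (H-E)\,q^{-2}h^{1/2}\e^{\i S}=q^{-2}h^{7/2}\e^{\i S}Q,\qquad
 Q=Q_\parallel+Q_\perp+h^{-1}U,
\end{equation}
with the symmetric operators
\begin{align*}
 Q_\parallel&=2\Re(vD_t+\Phi_yD_y)+h^{1/2}(D_t^2+D_y^2)h^{1/2},\\
 Q_\perp&=\sum_jc_j\big(2\Re(\nabla_{\omega_j}\Phi\cdot\pi_j)
 -h\Delta_{\omega_j}\big).
\end{align*}

\subsection{An energy estimate}

Let $\Diff$ be the algebra generated by $hD_t$, $hD_y$, $h\pi_\pm$ and the
smooth functions of $(h,\epsilon,y,\omega_1,\omega_2)$. Commutators in $\Diff$
belong to $h\Diff$. Principal symbols are taken at $h=0$, and those of the
listed operators are denoted $\mu_t,\mu_y,\mu_\pm$. Let
\begin{equation*}
 \vZ=\set{z=0,\ \mu_t=\mu_y=0,\ \mu_\pm=0}.
\end{equation*}
The \emph{ridge value} of an operator in $\Diff$ is the restriction of its
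principal symbol to $\vZ\cap\set{y=\epsilon=0}$.

Let $\vF$ be the class of families $f$ of smooth functions, vanishing for
$\tau>2$, with the following two properties. Every derivative is bounded by a
power of $h^{-1}$. For every sequence from the family and every sequence
$t_n\to\infty$, the translates $f(\cdot+t_n)$ have their wave front set, for the
parameter $\e^{-t_n/2}$, in $\vZ$. This class is invariant under $\Diff$ and
under real powers of $h$. By Proposition \ref{prop:WF}, Lemma \ref{lem:eject}
\ref{it:e2} and elliptic regularity, $w\in\vF$. For the same reasons $Qw$ is
zero or a ridge amplitude, up to an error all of whose derivatives are
$\vO(h^\infty)$.

Suppose $T\in\Diff$, and that $\eta$ exceeds the supremum of the modulus of its
symbol on the part of $\vZ$ over $\Omega_\delta$. Then for $f\in\vF$, and for
compactly supported cutoffs $\theta(t,y)$ in $\Omega_\delta$ with uniformly
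bounded derivatives,
\begin{equation}\label{eq:star}
 \norm{T\theta f}\le\eta\norm{\theta f}+C.
\end{equation}
Indeed, on a unit interval of large $t$ this is the standard bound of a
semiclassical operator by its symbol on the wave front set, with an error
$\vO(h^\infty)$. These bounds are summed with a quadratic partition of unity.

For $f\in\vF$ we define the \emph{order}
\begin{equation*}
 \ord f=\sup\set[\big]{N\mid h^{-N}f\text{ is bounded in }L^2(\Omega_\delta)
 \text{ for some }\delta>0}\in(-\infty,\infty].
\end{equation*}
By \eqref{eq:star}, $\ord(Tf)\ge\ord f$ for $T\in\Diff$.

\begin{lemma}\label{lem:energy}
Let $F,G\in\vF^n$ and $\i QF=v_0\vC F+G$. Here $\vC$ is a matrix over $\Diff$
whose ridge value is a constant matrix with spectrum in
$\set{\Re\le-\lambda}$, $\lambda\in\R$. Then $\ord F\ge\min(\lambda,\ord G)$.
\end{lemma}

\begin{proof}
It suffices to show that $\ord F\ge N$ whenever
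$N<\min(\lambda,\ord G,\ord F+1/2)$. The operator $\i[Q,h^{-N}]h^N\in\Diff$ has
ridge value $Nv_0$. Replacing $F$ by $h^{-N}F$ we may therefore take $N=0$.
After a constant change of basis the ridge value of $\vC$ has negative definite
real part. For small $\delta$ the norm of $G$, and all expressions
$\inp{F,hTF}$ with $T\in\Diff$, are now bounded.

Let $\theta=\chi_+(t)\chi_-(3\abs y/\delta)\chi_-(t-t_1)$, where $t_1\ge2$ is
arbitrary subject to $E\e^{t_1+2}<\delta$. By \eqref{eq:star}, if $\delta$ is
small,
\begin{equation*}
 -\inp{\i[Q,\theta^2]}_F=2\Re\inp{\theta^2F,\i QF}\le-c\norm{\theta F}^2+C,
 \qquad c>0.
\end{equation*}
On the other hand
\begin{equation*}
 \i[Q,\theta^2]=2\Re\big((\partial_t\theta^2)(v+hD_t)
 +(\partial_y\theta^2)(\Phi_y+hD_y)\big).
\end{equation*}
The derivative of $\chi_+(t)$ gives a bounded contribution. The rest of
$-\partial_t\theta^2$, as well as $-\operatorname{sgn}(y)\partial_y\theta^2$, is
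the square of a smooth cutoff. On $\vZ$, over the respective supports, the
symbols $v+\mu_t$ and $\operatorname{sgn}(y)(\Phi_y+\mu_y)$ have positive lower
bounds. So \eqref{eq:star} gives $-\inp{\i[Q,\theta^2]}_F\ge-C$. Hence
$\norm{\theta F}$ is bounded independently of $t_1$, that is, $\ord F\ge0$.
\end{proof}

\subsection{Iterated regularity}

Let $\vM\subset\vF$ be the set of families $h^{-k}Tw$ with $k\in\N$ and
$T\in\Diff$.

\begin{proposition}\label{prop:reg}
For all $f\in\vM$
\begin{gather*}
 \ord(zf)\ge\ord f+\sigma,\qquad\ord(\pi_\pm f)\ge\ord f-\sigma,\\
 \ord(D_tf)\ge\ord f,\qquad\ord(D_yf)\ge\ord f.
\end{gather*}
\end{proposition}

\begin{proof}
Let $N_0=\min(0,\ord w)$.

{\bf I} (interpolation). Let $Y$ be one of the eleven components of
$(z,h\pi_+,h\pi_-,hD_t,hD_y)$. Suppose that $\lambda\le1$ and
$\ord(Y^kw)\ge k\lambda+N_0$ for all $k$. We claim that
$\ord(Yf)\ge\ord f+\lambda$ for all $f\in\vM$.

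Put $o_k=\ord(Y^kf)$. Each commutator with $Y$ gains a factor $h$, so
$o_k\ge k\lambda-C_f$. Integration by parts gives
$2o_k\ge o_{k-1}+\min(o_{k+1},o_k+1)$. If $o_1-o_0=d<\lambda$, this inequality
yields $o_{k+1}-o_k\le d$ for all $k$, a contradiction.

{\bf II} (the factor $z$). Denote the eleven components by $Y_i$. We have
$\i[Q,Y_i]\in\Diff$. We compute its principal symbol, indicated by a prime,
using $\nabla_{\omega_j}\tau=2z-\tau\omega_j$, $c_j(0)=2$ and
$\partial_th=-h/2$. Modulo terms of the form (a symbol with ridge value zero)
times (the symbol of some $Y_j$),
\begin{align}\label{eq:lin}
\begin{split}
 z'&=16\phi z+4\mu_+,\qquad\mu_+'=-4U_1z-(v_0+16\phi)\mu_+,\\
 \mu_-'&=-v_0\mu_-,\qquad\mu_t'=-v_0\mu_t,\qquad\mu_y'=-v_0(1+2\gamma)\mu_y.
\end{split}
\end{align}
Here $U_1=\partial_\tau U(0,0,0)=16\phi^2+v_0\phi+1/(8\sqrt2)$. The first block
has trace $-v_0$ and determinant $\sqrt2$, so its eigenvalues are
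$-v_0\varsigma$ and $-v_0(1-\varsigma)$. Thus
\begin{equation*}
 \i[Q,Y_i]\in v_0\sum_j\vC_{ij}Y_j+h\Diff,
\end{equation*}
where the ridge value of $\vC$ is constant with spectrum in
$\set{\Re\le-\sigma}$.

Let $F_k$ be the vector of all $Y_{i_1}\cdots Y_{i_k}w$. Commuting coefficients
to the left we get
\begin{equation*}
 \i QF_k=v_0\vC^{(k)}F_k+\sum_{l=1}^kh^lT_{kl}F_{k-l}
 +\i\big(Y_{i_1}\cdots Y_{i_k}Qw\big),
\end{equation*}
with matrices $T_{kl}$ over $\Diff$. The ridge value of $\vC^{(k)}$ is the
$k$-fold Kronecker sum of that of $\vC$, with spectrum in
$\set{\Re\le-k\sigma}$. The last term has order at least $k\sigma$, by
\eqref{eq:ampl} and $\sigma\le1/2$. Lemma \ref{lem:energy} and induction give
$\ord F_k\ge k\sigma+N_0$. By Step I every $Y_i$ raises the order by $\sigma$.
This proves the assertion on $z$, and for $Z\le2$ also the one on $\pi_\pm$.

{\bf III} (angular derivatives, $Z\ge3$). Let $X_i$ be the components of
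$(\pi_+,\pi_-,D_t,D_y)$, and note that $[X_i,\Diff]\subset\Diff$. The
computation \eqref{eq:lin}, without the factor $h$ and the term $U$, gives
\begin{equation*}
 \i[Q_\parallel+Q_\perp,X_i]\in v_0\sum_j\vC_{ij}X_j+\Diff,
\end{equation*}
where the ridge value is now diagonal with entries $\sigma,0,0,-2\gamma$ on the
four groups. Let $F_k$ be the vector of all $X_{i_1}\cdots X_{i_k}w$. It obeys
an equation as in Lemma \ref{lem:energy} with $\lambda=-k\sigma$, in which $G$
has three kinds of terms. The derivatives of $Qw$ have order at least
$-k\sigma$. Next there are terms in $\Diff\,F_{k-l}$, $l\ge1$. Finally there are
products of $F_{k-l}$, $l\ge1$, with an $l$-th derivative of $h^{-1}U$. Such a
derivative is $h^{-1}$ times a smooth function vanishing to order
$\max(2J+2-l,0)$ at $z=0$. By Step II and $2(J+1)\sigma\ge1$ it lowers the order
by at most $l\sigma$. By induction $\ord F_k\ge-k\sigma+N_0$. Now apply Step I
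to $h\pi_\pm$ with $\lambda=1-\sigma$.

{\bf IV} (the derivatives $D_t$ and $D_y$). By what is proved, the operator
$Q_\perp+h^{-1}U$ does not lower the order on $\vM$. Indeed
$\nabla_{\omega_j}\Phi=\vO(z)$, $1-2\sigma\ge0$ and $2(J+1)\sigma-1\ge0$. The
same holds for its iterated commutators with $D_t$ and $D_y$. For
$X=(D_t,D_y)$ we have
$\i[Q_\parallel,X_i]\in v_0\sum_j\vC_{ij}X_j+\Diff$ with ridge value
$\operatorname{diag}(0,-2\gamma)$. Lemma \ref{lem:energy} with $\lambda=0$ and
induction show that all $(t,y)$-derivatives of $w$ have order at least $N_0$.
Now apply Step I to $hD_t$ and $hD_y$ with $\lambda=1$.
\end{proof}

\subsection{The distribution of the flux}

With integrals taken over $\S^2\times\S^2$ we define functions of $(t,y)$,
\begin{gather*}
 n=\int\abs w^2,\qquad j=\Re\int\bar w\,(v+hD_t)w,\\
 j_y=\Re\int\bar w\,(\Phi_y+hD_y)w.
\end{gather*}
Apart from the cutoff in $\tau$, $j\,\d y$ is the flux of the current
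$\Re(\bar u\,pu)$ through the sphere $r=\e^t$. The form of $Q$ gives the exact
identity
\begin{equation}\label{eq:cont}
 \partial_tj+\partial_yj_y=-\Im\int\bar w\,Qw.
\end{equation}

\begin{proposition}\label{prop:flux}
We have $\ord w\ge\gamma$. There is $\delta>0$ such that for $t\ge1$ and
$\abs y,\epsilon<\delta$
\begin{align}\label{eq:transport}
\begin{split}
 j&=v(y,\epsilon,0)\,n+\vO(h^{2\gamma+\sigma}),\\
 \partial_tj+\partial_y(bj)&=-\Im\int\bar w\,Qw+\vO(h^{2\gamma+\sigma}).
\end{split}
\end{align}
\end{proposition}

\begin{proof}
Let $N=\min(\gamma,\ord w)$. We write $\vO(h^{a-})$ for a quantity which, for
each $a'<a$, is $\vO(h^{a'})$ for $t\ge1$ and small $\abs y$, $\epsilon$. By
Proposition \ref{prop:reg} and Sobolev's inequality in $(t,y)$, the norms in
$L^2(\S^2\times\S^2)$ of the $(t,y)$-derivatives of $w$ are $\vO(h^{N-})$. Those
of $zw$ are $\vO(h^{N+\sigma-})$. The functions $v-v(y,\epsilon,0)$ and
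$\Phi_y-bv$ are divisible by $\tau$, and $2\sigma\le1$. Hence
$j-v(y,\epsilon,0)n$ and $\partial_y(j_y-bj)$ are $\vO(h^{2N+2\sigma-})$. By
\eqref{eq:cont} we obtain \eqref{eq:transport} with this error, and it remains
to show that $N=\gamma$.

The source term is $\vO(h^{N+\gamma-})$ by \eqref{eq:ampl}. Along a solution of
\eqref{eq:b},
\begin{equation}\label{eq:char}
 \frac\d{\d t}\big(j\,\partial_\kappa y\big)
 =\big(\partial_tj+\partial_y(bj)\big)\partial_\kappa y.
\end{equation}
Such a solution stays in the region when $t$ decreases, and $\partial_\kappa y$
is comparable with $h^{-2\gamma}$ by \eqref{eq:jac}. Integrating from $t=1$ we
find that $j$, and hence $n$, is $\vO(h^{a-})$ with
$a=\min(2\gamma,2N+2\sigma,N+\gamma)$. So $2\ord w\ge a$, which is impossible if
$N<\gamma$.
\end{proof}

The next result replaces Wannier's hypothesis. It says that near threshold the
flux is uniformly distributed in the label $\kappa$.

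\begin{corollary}\label{cor:uniform}
Let $\psi\in\vS$, and let $j_E$ be the function $j$ belonging to
$R(E+\i0)\psi$. There exists the limit
\begin{equation}\label{eq:c}
 c(\psi)=\lim_{t\to\infty}\e^{\gamma t}j_0(t,0)\ge0.
\end{equation}
Moreover $j_E(t,y)\,\partial_\kappa y\to c(\psi)$ as $t\to\infty$, uniformly for
$\abs y<\delta$ and $0\le E\e^t<\delta$.
\end{corollary}

\begin{proof}
Here $Qw=\vO(h^\infty)$, so the right-hand side of \eqref{eq:char} is
$\vO(\e^{-\sigma t/2})$. For $E=0$ and $y=0$ this gives \eqref{eq:c}. In general
it shows that $j_E\partial_\kappa y$ differs by $\vO(\e^{-\sigma t_0/2})$ from
its value on the same solution at an earlier time $t_0$. For fixed $t_0$, and
$t\to\infty$, both $E$ and $y(t_0)$ tend to zero uniformly. By Proposition
\ref{prop:res} \ref{it:r2}, elliptic regularity and \eqref{eq:jac}, the earlier
value tends to $\e^{\gamma t_0}j_0(t_0,0)$. Finally let $t_0\to\infty$.
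\end{proof}

\section{Proof of the threshold law}\label{sec:proof}

We fix $\psi\in\vS$ and pass to the length scale $1/E$. Let
\begin{equation*}
 \hbar=\sqrt E,\qquad P=\hbar^2p^2+V-1,\qquad
 u=\hbar^{-\gamma-9/2}\big(R(E+\i0)\psi\big)(\cdot/\hbar^2).
\end{equation*}
Outside any neighbourhood of the origin, $Pu=\vO(\hbar^\infty)$ in every
$L^2_s$. By Proposition \ref{prop:res} \ref{it:r3}, for some $N$,
\begin{equation}\label{eq:apriori}
 \norm u_{H^2_{-1}}\le C\hbar^{-N}.
\end{equation}

\subsection{The semiclassical limit at finite distances}

\begin{lemma}\label{lem:defect}
For $a\in\Cc(T^*\widetilde\bX)$ the functions $\Op(a)\tilde u$ are bounded in
$L^2$. Suppose $a$ is $\mathsf G$-invariant, and that $G$ is an operator on
$\bX$ whose lift, applied to $\tilde u$, equals $\Op(a)\tilde u+\vO(\hbar^\infty)$
up to terms $\hbar\Op(a_1)\tilde u$ with $a_1$ bounded in $\Cc$. Then
\begin{equation}\label{eq:defect}
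 \lim_{\hbar\to0}\inp G_u=2c(\psi)\int_\R\int a\,\d s\,\d\kappa,
\end{equation}
where the inner integral is along the ejection orbit with energy $1$ and label
$\kappa$.
\end{lemma}

\begin{proof}
The scaling multiplies the labels by $E^{-\gamma}$, and $u$ is normalized so
that the flux is multiplied by the same factor. Consider the region
$\abs y<\delta$, $0<r<\delta$. By \eqref{eq:transport} and Corollary
\ref{cor:uniform}, the projection of $\abs u^2\d x$ to the variables $(t,y)$
converges there, locally uniformly, to
\begin{equation*}
 c(\psi)\,r^{3/2}v^{-1}\,\d t\,\d\kappa=2c(\psi)\,\d s\,\d\kappa.
\end{equation*}
In particular $u$ is locally bounded in $L^2$ in this region. By Proposition
\ref{prop:WF} the backward orbit of each finite point of $\WF(\tilde u)$ enters
the region. The propagation estimate for $\widetilde P$ now gives the first
assertion.

Any semiclassical defect measure of $\tilde u$ is supported on ejection orbits
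and invariant under the flow of $\widetilde H$. The inner product of $L^2(\bX)$
carries the weight $q^2$ on $\widetilde\bX$, and this weight converts the time
element of $\widetilde H$ to $\d s$. On invariant functions the weighted measure
is therefore $\d s$ times a measure in $\kappa$, which was just computed.
\end{proof}

\subsection{The upper bound}

Fix a small $\eta>0$ and a probability density $\varphi_0\in\Cc((1,1+\eta))$,
and put
\begin{equation*}
 m(x)=\int\max\big(r,\ \lambda r_1,\ \lambda r_2,\
 \lambda\abs{x_1+x_2}/\sqrt2\big)\,\varphi_0(\lambda)\,\d\lambda.
\end{equation*}
This is a function of Yafaev type. It is convex, rotation invariant, homogeneous
of degree $1$, and $r\le m\le(1+\eta)r$. It is smooth for $x\ne0$, since at most
one of the last three entries exceeds $r$. In a conical neighbourhood of each
collision plane it is a constant $\bar\lambda>1$ times the length of the
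projection onto that plane. We denote such neighbourhoods of $\set{x_j=0}$ by
$\bX_j$. By Lemma \ref{lem:fate}, $m$ increases along the ejection orbits. Let
\begin{equation*}
 B=\Re(\nabla m\cdot\hbar p)-m^{-1/2}.
\end{equation*}

We make $B$ self-adjoint by cutting off its coefficients in $\set{m<1}$.
Functions of $B$ will be applied only to vectors supported in $\set{m\ge\rho}$
with $\rho$ large. By pseudolocality we may then, up to $\vO(\hbar^\infty)$, cut
off the result to $\set{m\ge\rho/2}$, and we do so tacitly. Along the flow of
$\nabla m$ the function $m$ increases at rate at least one, while
$\nabla^2m=\vO(1/m)$. So, within $\set{m\ge1}$, the derivatives of the flow grow
polynomially in time. Hence functions of $B$ are bounded on weighted Sobolev
spaces, on $\vB^*$ and on $\vB^*_0$, and the usual commutator expansions are
valid.

Let $\chi^\Lambda=\chi_-(m/\Lambda)$. Suppose $G$ is bounded on $\vB^*$ and
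$\vB^*_0$, and maps the rescaled quasi-mode $v_\alpha^+[g]$ to
$v^+_\alpha[G_\alpha g]$ modulo $\vB_0^*$, with real functions $G_\alpha$. For
the operators $G$ used below the \emph{flux at infinity} is
\begin{equation}\label{eq:Iinf}
 I_\infty(G):=\lim_{\Lambda\to\infty}\frac2\hbar
 \Im\inp{G\chi^\Lambda u,[P,\chi^\Lambda]u}
 =2\pi E^{-\gamma}\sum_\alpha\int G_\alpha\abs{\Gamma_\alpha(E)\psi}^2.
\end{equation}
Indeed $u,pu\in\vB^*$. By Theorem \ref{thm:Sk} \ref{it:asym} we may approximate
$u$, first in the left entry and then in the right one, by finite sums of smooth
quasi-modes, and for these the formula is a direct computation. On a smooth
quasi-mode $B$ acts modulo $\vB_0^*$ as multiplication by
$E^{-1/2}k_\alpha m(\hat x_a)$. So \eqref{eq:Iinf} applies to $G=F(B)$, with
$G_\alpha=F(E^{-1/2}k_\alpha m)$.

\begin{lemma}\label{lem:upper}
$\displaystyle\limsup_{E\to0_+}\pi E^{-\gamma}\norm{\Gamma_0(E)\psi}^2\le
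2\kappa_*c(\psi)$.
\end{lemma}

\begin{proof}
Let $g\in\Cc((1,3))$ be real, $F(\lambda)=\int_\lambda^\infty g^2$, and
$\chi_\rho=\chi_+(m/\rho)$. The radius $\rho$ is large, independently of $g$ and
$\hbar$.

{\bf I} (the flux at radius $\rho$). Let
$I_\rho=-\frac2\hbar\Im\inp{F(B)\chi_\rho u,[P,\chi_\rho]u}$. The operator $B$
does not differentiate with respect to $x_j$ in $\bX_j$. So it lifts to a smooth
operator on $\widetilde\bX$, and so does $[P,\chi_\rho]$. The lift of $B$ is
elliptic and positive on $\Sigma_1\cup\Sigma_2$, and $F$ and $g$ vanish near
$+\infty$. By Proposition \ref{prop:WF}, $F(B)$ and $g(B)$ thus act locally on
$\tilde u$ as operators with compactly supported symbols. Lemma \ref{lem:defect}
gives
\begin{equation}\label{eq:Irho}
 \norm{g(B)[P,\chi_\rho]u}=\vO(\hbar),\qquad
 \lim_{\hbar\to0}I_\rho=2c(\psi)\iint F(B)\,\frac{\d\chi_\rho^2}{\d s}\,
 \d s\,\d\kappa,
\end{equation}
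where the last $B$ stands for the symbol $\nabla m\cdot\xi-m^{-1/2}$.

{\bf II} (commutators). Let $T_0=P$ and $T_{k+1}=\frac\i\hbar[T_k,B]$. Near each
collision plane $B$ commutes with the singular potential, and in $\bX_j$ it
commutes with $p_j$. Define $p'$ to be $p_2$ in $\bX_1$, $p_1$ in $\bX_2$, and
$p$ elsewhere. For $k\ge1$ the operator $T_k$ is then a quadratic form in
$(1,\hbar p')$ with smooth coefficients of size $\vO(m^{-k})$. In particular
\begin{equation*}
 T_1=2\,\hbar p\cdot\nabla^2m\,\hbar p+m^{-3/4}Bm^{-3/4}+\vO(m^{-2}),
\end{equation*}
where the last term is a multiplication operator. Put
\begin{equation*}
 Y(g)=\norm{m^{-1}g(B)\chi_\rho u}^2+\norm{m^{-1}\hbar p'g(B)\chi_\rho u}^2.
\end{equation*}
We call a quantity a \emph{remainder} if, for $\Lambda\to\infty$, it is bounded
by $C\hbar(1+\sum_iY(g_i))$ for finitely many real $g_i\in\Cc((1,3))$.

Let $u_\Lambda=\chi^\Lambda\chi_\rho u$ and $f=g(B)u_\Lambda$. We use the
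expansion
\begin{equation*}
 \frac\i\hbar[P,F(B)]\sim\sum_{k\ge1}\frac{(-\i\hbar)^{k-1}}{k!}F^{(k)}(B)T_k,
\end{equation*}
and the similar one for $[T_k,g(B)]$. They show that
$\frac\i\hbar[P,F(B)]+g(B)T_1g(B)$ is a finite sum of terms
$\hbar^{k-1}g_1(B)T_kg_2(B)$ with $k\ge2$ and $g_i\in\Cc((1,3))$, up to an
arbitrarily high power of $\hbar/m$. The latter is negligible by
\eqref{eq:apriori}. On the other hand
$\inp{\frac\i\hbar[P,F(B)]}_{u_\Lambda}
=\frac2\hbar\Im\inp{F(B)u_\Lambda,Pu_\Lambda}$ tends to
$I_\infty(F(B))-I_\rho+\vO(\hbar^\infty)$. Hence
\begin{equation}\label{eq:balance}
 I_\infty(F(B))+\inp{T_1}_f=I_\rho+\text{remainder}.
\end{equation}

{\bf III} (positivity). Since $B\ge1$ on $\supp g$ and $\rho$ is large, up to a
remainder
\begin{equation}\label{eq:pos}
 \inp{T_1}_f\ge\tfrac12\norm{m^{-3/4}f}^2+2\inp{\hbar p\cdot\nabla^2m\,\hbar p}_f,
\end{equation}
and both terms are non-negative. We claim that, up to a remainder, the
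right-hand side controls $\norm{m^{-1}\hbar p'f}^2$. In $\bX_1$ we have
$m=\bar\lambda r_2$. There the Hessian term controls the angular part of $p_2$,
while the radial part is expressed by $B$, which is bounded on $\supp g$. The
cone $\bX_2$ is similar. Let $\vartheta$ be homogeneous of degree $0$, equal to
one outside $\bX_1\cup\bX_2$ and zero near $\set{x_1=0}\cup\set{x_2=0}$. On the
support of $\vartheta f$ the potential is bounded below, so
\begin{equation*}
 \norm{\vartheta m^{-1}\hbar pf}^2\le C\norm{m^{-1}f}^2
 +2\abs{\inp{\vartheta^2m^{-2}f,Pf}}.
\end{equation*}
The last term is a remainder, by the expansion of $[P,g(B)]$ and the first part
of \eqref{eq:Irho}. This proves the claim. Letting $\Lambda\to\infty$ in
\eqref{eq:balance} and \eqref{eq:pos} we get, for some $c_0>0$,
\begin{equation}\label{eq:iter}
 I_\infty(F(B))+c_0Y(g)\le I_\rho+C\hbar\Big(1+\sum_iY(g_i)\Big).
\end{equation}

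{\bf IV} (conclusion). In \eqref{eq:iter} we have $I_\infty(F(B))\ge0$ and
$I_\rho=\vO(1)$ for every $g$. By \eqref{eq:apriori}, $Y(g)=\vO(\hbar^{-2N})$
for every $g$. Iterating \eqref{eq:iter} we obtain $Y(g)=\vO(1)$, and then
$I_\infty(F(B))\le I_\rho+\vO(\hbar)$.

Now take $\supp g\subset(1+\eta,1+2\eta)$ and $\int g^2=1$. For the break-up
channel $G_0=F(m)=1$, so
$2\pi E^{-\gamma}\norm{\Gamma_0(E)\psi}^2\le I_\rho+\vO(\hbar)$. The
$s$-integral in \eqref{eq:Irho} lies in $[0,1]$. By Lemma \ref{lem:fate}
\ref{it:bound} it vanishes for $\kappa$ outside a bounded set independent of
$\rho$ and $\eta$. It tends to zero as $\rho\to\infty$ if $k(\kappa)>1+2\eta$,
because $B\to\bar\lambda k(\kappa)$ on such an orbit. Thus
\begin{equation*}
 \limsup_{E\to0_+}\pi E^{-\gamma}\norm{\Gamma_0(E)\psi}^2\le c(\psi)\Big(2\kappa_*
 +\abs[\big]{\set{\abs\kappa>\kappa_*\mid k(\kappa)\le1+2\eta}}\Big).
\end{equation*}
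The last sets are bounded, and they decrease to the empty set as $\eta\to0$.
\end{proof}

\subsection{The lower bound}

\begin{lemma}\label{lem:lower}
For every open rotation invariant $O\subseteq\S^5$
\begin{equation*}
 \liminf_{E\to0_+}\pi E^{-\gamma}\int_O\abs{\Gamma_0(E)\psi}^2\ge
 2\kappa_*c(\psi)\,\mathsf P_Z(O).
\end{equation*}
\end{lemma}

\begin{proof}
Let $0\le\varphi\le1$ be a rotation invariant test function supported in the
cone over $O$, away from the collision planes. Let $F$ be smooth and
non-decreasing, zero on $(-\infty,1-2\eta]$ and one on $[1-\eta,\infty)$. Put
\begin{equation*}
 a=\chi_+(r/\rho)\,a_0,\qquad a_0=(1-r^{-1/2})\,
 F(\hat x\cdot\hat\xi-r^{-1/2})\,F(\varphi(\xi)-r^{-1/2}).
\end{equation*}
If $\eta$ is small, $x$ stays on $\supp a$ in a closed cone avoiding the
collision planes. There we use the Weyl calculus for the metric
$\inp x^{-2}\d x^2+\d\xi^2$ \cite[Chapter 18]{Ho}, inserting cutoffs to a
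slightly larger cone.

Let $\mathsf H$ be the Hamilton field of $\xi^2+V$. On $\supp a$
\begin{equation*}
 \mathsf H(-r^{-1/2})\ge2c_0r^{-3/2},\qquad
 \mathsf H(\hat x\cdot\hat\xi)\ge-Cr^{-2},\qquad
 \abs{\mathsf H\varphi}\le Cr^{-2},
\end{equation*}
with $c_0>0$. For large $\rho$ it follows that
\begin{equation*}
 \mathsf Ha^2\ge a_1+c_0r^{-3/2}a^2,\qquad
 a_1=a_0^2\,\mathsf H\chi_+^2(r/\rho)\ge0.
\end{equation*}
Formula \eqref{eq:Iinf} applies to $G=\Op(a^2)$, with $G_0=F(\varphi)^2\le1_O$
and $G_\alpha=0$ for $\alpha\ne0$. We apply the sharp G{\aa}rding inequality to
$\chi^\Lambda u$ and let $\Lambda\to\infty$. Using \eqref{eq:apriori} we find
\begin{align*}
 \inp{\Op(a_1)}_u&+c_0\norm{r^{-3/4}\Op(a)u}^2\\
 &\le2\pi E^{-\gamma}\int_O\abs{\Gamma_0(E)\psi}^2
 +C\hbar\norm{r^{-1}\Op(\tilde a)u}^2+\vO(\hbar^\infty).
\end{align*}
Here $\tilde a$ is elliptic on $\supp a$. It has the same form as $a$, with the
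supports of $\chi_+$ and $F$ slightly enlarged.

The first term on the left is $\vO(1)$ by Lemma \ref{lem:defect}, and the first
term on the right is $\vO(1)$ by Lemma \ref{lem:upper}. Iteration over finitely
many nested symbols, starting from \eqref{eq:apriori}, gives
$\norm{r^{-1}\Op(\tilde a)u}=\vO(1)$. Consequently
\begin{equation*}
 \liminf_{E\to0_+}\pi E^{-\gamma}\int_O\abs{\Gamma_0(E)\psi}^2\ge
 c(\psi)\iint a_1\,\d s\,\d\kappa.
\end{equation*}
If $\abs\kappa<\kappa_*$ and $\varphi(\xi^\infty)=1$, then $a_0\to1$ along the
orbit, and $\int a_1\,\d s\to1$ as $\rho\to\infty$. We use Fatou's lemma and let
the sets $\set{\varphi=1}$ exhaust the part of $O$ outside the collision planes.
These planes have $\mathsf P_Z$-measure zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} \ref{it:law} and \ref{it:share}]
For $\psi\in\vS$, Lemmas \ref{lem:upper} and \ref{lem:lower} give the limit in
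\ref{it:law} with
\begin{equation}\label{eq:W}
 \vW(\psi)=\frac{2\kappa_*}\pi\,c(\psi).
\end{equation}
Convergence of the total masses, together with the lower bound on open sets,
gives weak convergence of the measures on $\S^5/SO(3)$. This is \ref{it:share}.

Let $\psi\in L^2_\infty$, and let $f\in\Cc(\R)$ be one near $[0,1]$. Then
$f(H)\psi\in\vS$ and $R(E+\i0)(1-f(H))\psi\in L^2\subset\vB_0^*$. So
$\Gamma_0(E)\psi=\Gamma_0(E)f(H)\psi$, and both limits exist for $\psi$. With
Theorem \ref{thm:Sk} \ref{it:asym} we see that $E^{-\gamma/2}\Gamma_0(E)\psi$ is
bounded on $(0,1]$. The Banach--Steinhaus theorem on the Fr\'echet space
$L^2_\infty$ yields $s$ and the bound in \ref{it:law}. The limits extend to
$L^2_s$ by density.
\end{proof}

\section{Non-vanishing of the Wannier form}\label{sec:nonzero}

\begin{proof}[Proof of Theorem \ref{thm:main} \ref{it:nonzero}]
We take $E=0$.

{\bf I} (an approximate solution on the ridge). At $y=0$, and on functions of
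$(t,\tau)$, the leading part of $\i Q$ is
\begin{equation}\label{eq:model}
 2v_0\partial_t+v_0\gamma+16\phi\,(2\tau\partial_\tau+1)
 -16\i h\,\partial_\tau\tau\partial_\tau+\i h^{-1}U.
\end{equation}
The omitted terms gain a positive power of $h$ on ridge amplitudes. Let
\begin{equation*}
 G=\exp(-\tau/h^{2\sigma})\ \text{ for }Z\ge3,\qquad
 G=\exp\big(-\i\varsigma v_0\tau/(16h)\big)\ \text{ for }Z\le2.
\end{equation*}
Both are Gaussians in $z/h^\sigma$. For $Z\ge3$ the first three terms of
\eqref{eq:model} annihilate $h^{\gamma-\varsigma}G$, and the last two gain the
positive powers $1-2\sigma$ and $2(J+1)\sigma-1$. For $Z\le2$ we have $\phi=0$
and $U=\tau/(8\sqrt2)+\vO(\tau^2)$. By \eqref{eq:roots}, the operator
\eqref{eq:model} without the term $\vO(\tau^2)$ then annihilates
$h^{\gamma-\varsigma}G$, and that term gains a factor $h$.

Let $Y$ be a nonzero homogeneous harmonic polynomial of degree $l$ in
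$\omega_1-\omega_2$. For the last assertion of \ref{it:nonzero}, let instead $Y$
be a component of $h^{-\varsigma}z$. In the first case derivatives falling on
$Y$ gain a positive power of $h$. In the second case the $t$-derivative adds the
factor $v_0\varsigma$ to leading order, and the angular derivatives add
$-v_0\varsigma$. Hence
\begin{equation*}
 w_0=\chi_+(t)\chi_-(4\abs y/\delta_0)\chi_-(2\tau)\,h^{\gamma-\varsigma}GY
\end{equation*}
and $g=Qw_0$ are ridge amplitudes, and for some $\eta>0$
\begin{equation}\label{eq:better}
 \norm{g(t,0,\cdot)}_{L^2(\S^2\times\S^2)}=\vO(h^{\gamma+\eta}).
\end{equation}
For the flux $j$ of $w_0$, the quantity $\e^{\gamma t}j(t,0)$ has a positive
limit $c_Y$.

{\bf II} (truncated sources). Let $u_0=q^{-2}h^{1/2}\e^{\i S}w_0$,
$\chi_T=\chi_-(t-T)$ and
\begin{equation*}
 \psi_T=\chi_THu_0=q^{-2}h^{7/2}\e^{\i S}\chi_Tg,\qquad u_T=R(0+\i0)\psi_T;
 \qquad T\ge2,
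\end{equation*}
cf.\ \eqref{eq:conj}. The $\psi_T$ are test functions in $\vS$ with the required
symmetry. The operator $A$ is diagonalized by the Fourier transformation in $t$,
and $\partial_tS=v/h$ with $v$ close to $v_0$ for small $\tau$. By
non-stationary phase, the part of $q\psi_T$ over a unit interval of $t$
contributes $\vO((\abs j+1/h)^{-\infty})$ to $\norm{\Pi_jq\psi_T}$, unless $j$
is positive and comparable with $1/h$. So $\set{q\psi_T}$ is outgoing. All $u_T$
lie in one eigenspace of $L^2$. By Proposition \ref{prop:res} the family
$(0,u_T)$ is admissible.

Next, $u_T\to u_0$ as $T\to\infty$. For a test function $\varphi$ supported away
from the collision planes,
\begin{equation*}
 \inp{\varphi,u_T-\chi_Tu_0}
 =-\inp[\big]{\overline{R(0+\i0)\bar\varphi},[H,\chi_T]u_0}.
\end{equation*}
Rescale with $\hbar=\e^{-T/2}$. The right entry has compact support and wave
front set in $\set{x\cdot\xi>0}$. By Proposition \ref{prop:WF} the left entry
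has wave front set in $\set{x\cdot\xi<0}$. So the pairing is
$\vO(\hbar^\infty)$. By elliptic estimates $u_T\to u_0$ in $C^\infty$ away from
the collision planes.

{\bf III} (the coefficient). Let $j_T$ be the flux of $u_T$. We apply
Proposition \ref{prop:flux} at $y=0$. By $\ord w\ge\gamma$, Proposition
\ref{prop:reg} and \eqref{eq:better}, there is $\eta'>0$ such that
$\partial_t(\e^{\gamma t}j_T(t,0))=\vO(\e^{-\eta't})$ uniformly in $T$. Thus
\begin{equation*}
 c(\psi_T)=\e^{\gamma t}j_T(t,0)+\vO(\e^{-\eta't}).
\end{equation*}
Letting first $T\to\infty$ and then $t\to\infty$ we get $c(\psi_T)\to c_Y>0$. By
\eqref{eq:W}, $\vW(\psi_T)>0$ for large $T$.
\end{proof}

\section{Ionization by electron impact}\label{sec:impact}

\begin{proof}[Proof of Theorem \ref{thm:impact}]
We represent each incoming partial wave by a source in $L^2_s$, with $s$ from
Theorem \ref{thm:main}. Suppose the first electron is bound. Let
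\begin{equation*}
 H_1=p_1^2-Z/r_1,\qquad H_2=p_2^2-(Z-1)\chi_+(r_2)/r_2,\qquad
 \mathcal E=\ker(H_1-\lambda^\alpha).
\end{equation*}

{\bf I} (an effective one-body operator). For $r_2\ge2$ and $r_1\le r_2/2$ the
multipole expansion gives
\begin{equation*}
 H=H_1+H_2+\sum_{n=2}^NI_n+\vO(r_1^Nr_2^{-N-1}),
\end{equation*}
where $I_n$ is a polynomial in $x_1$, homogeneous of degree $-n$ in $x_2$. We
take $N\ge s+3$. As in Bloch's perturbation theory \cite{Bl} we construct
differential operators $\vJ=1+\sum_{n=2}^N\vJ_n$ and $\vV=\sum_{n=2}^N\vV_n$,
acting on $\mathcal E$-valued functions of $x_2$, such that
\begin{equation}\label{eq:Bloch}
 \Big(H_1+H_2+\sum_nI_n\Big)\vJ-\vJ(\lambda^\alpha+H_2+\vV)
\end{equation}
has coefficients $\vO(r_2^{-N-1})$. The coefficients of $\vJ_n$ and $\vV_n$ are
homogeneous of degree $-n$. Those of $\vV_n$ map $\mathcal E$ to itself, and
those of $\vJ_n$ map $\mathcal E$ to
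$\mathcal E^\perp\cap\bigcap_kH^2_k(\R^3)$.

Indeed the part of degree $-n$ in \eqref{eq:Bloch} is
$(H_1-\lambda^\alpha)\vJ_n-\vV_n$ plus terms already determined. Its component
in $\mathcal E$ determines $\vV_n$. The other component determines $\vJ_n$ by
means of the reduced resolvent of $H_1$, which preserves polynomial decay. Both
operators commute with rotations.

Let $f\in\Cc(\R)$ be one near $[-\lambda^\alpha,1-\lambda^\alpha]$, and put
$\vV'=\chi_+(r_2/\rho)\vV f(H_2)$. The norm of $\vV'$ from $L^2_{-3/4}$ to
$L^2_{3/4}$ is $\vO(\rho^{-1/2})$. For a normalized spherical harmonic $Y$ of
degree $l$, let $F_0$ be $u^\alpha$ times the generalized eigenfunction of $H_2$
with energy $k_\alpha^2$ and incoming data $Y$. Since
$k_\alpha^2\ge-\lambda^\alpha>0$, one-body scattering theory shows that $F_0$ is
continuous in $E\in[0,1]$ with values in $L^2_{-3/4}$, and bounded uniformly in
$Y$. For large $\rho$ the same holds for the Neumann series
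\begin{equation*}
 F=\big(1+(H_2-k_\alpha^2-\i0)^{-1}\vV'\big)^{-1}F_0.
\end{equation*}
It solves $(H_2+\vV'-k_\alpha^2)F=0$, and so it is bounded and continuous in
every $H^M_{-1}$. Modulo $\vB_0^*$ it equals $v_\alpha^-[Y]$ plus outgoing
two-cluster quasi-modes.

We also have $(1-f(H_2))F=-(1-f(H_2))(H_2-k_\alpha^2)^{-1}\vV'F$. Iterating this
identity with nested energy cutoffs gains $r_2^{-2}$ at each step. Hence every
weighted Sobolev norm of $(1-f(H_2))F$ is bounded by $C\norm F_{L^2_{-3}}$.

{\bf II} (the sources). Let
\begin{equation*}
 \Psi=\chi_+\big(r_2/(2\rho)\big)\chi_-(4r_1/r_2)\vJ F,\qquad
 \psi_Y(E)=(H-E)\Psi.
\end{equation*}
By Step I, $\psi_Y$ is continuous from $[0,1]$ to $L^2_s$, and
$\norm{\psi_Y(E)}_{L^2_s}\le C\norm F_{H^M_{-3}}$ for some $M$. The total
angular momenta occurring in $F$ differ from $l$ by a bounded amount, and $L^2$
maps $H^{M+2}_{-1}$ to $H^M_{-3}$. Therefore
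\begin{equation}\label{eq:ldecay}
 \norm{\psi_Y(E)}_{L^2_s}\le C\inp l^{-2}.
\end{equation}

Since $\Psi-F\in\vB_0^*$, Theorem \ref{thm:Sk} applied to
$\Psi-R(E+\i0)\psi_Y(E)$ gives
\begin{equation*}
 S_{0\alpha}(E)Y=-2\pi\i\,\Gamma_0(E)\psi_Y(E).
\end{equation*}
We sum over an orthonormal basis of spherical harmonics. By Theorem
\ref{thm:main} \ref{it:law}, \eqref{eq:ldecay} and dominated convergence,
$S_{0\alpha}(E)$ is a Hilbert--Schmidt operator and
\begin{equation*}
 \lim_{E\to0_+}E^{-\gamma}\sigma_\alpha^{\rm ion}(E)
 =\frac{4\pi^3}{\abs{\lambda^\alpha}}\sum_Y\vW(\psi_Y(0))<\infty.\qedhere
\end{equation*}
\end{proof}

\appendix
\section{Threshold resolvent bounds, proof of Proposition \ref{prop:res}}
\label{sec:app}

{\bf I} (smoothing). Let $R_0=(H+C_0)^{-1}$ with $C_0$ large. The iterated
commutators of $H$ with $A$ are linear combinations of $p^2$ and $V$. So $R_0$
and its iterated commutators with $A$ map $L^2_s$ to $H^2_s$ for all $s$. Since
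$A$ maps $H^1_{s+1}$ to $L^2_s$, induction gives
\begin{equation}\label{eq:smooth}
 A^kR_0^k:L^2_{s+k}\to L^2_s\quad\text{boundedly}.
\end{equation}
This proves \ref{it:r1}, as $Aq=q(A-\i)$.

{\bf II} (complex dilation). Let $\Re\lambda\ge0$, $\Im\lambda>0$,
$\abs\lambda\le2$ and $H_\theta=\e^{-2\i\theta}p^2+\e^{-\i\theta}V$. In the
imaginary part of $\e^{\i\theta}(H_\theta-\lambda)$ the potential drops out.
Thus for $0<\theta\le1$ and $f\in H^2$
\begin{equation}\label{eq:quad}
 \sin\theta\,\norm{pf}^2+\Im(\e^{\i\theta}\lambda)\norm f^2\le
 \abs{\inp{H_\theta-\lambda}_f}.
\end{equation}
Hence $H_\theta-\lambda$ is invertible, also for real $\lambda>0$. Let
$K_\theta=\e^{-2\i\theta}q^{-1}(H_\theta-\lambda)^{-1}q^{-1}$. Hardy's
inequality gives $q^{-2}\le2p^2$, so $\norm{K_\theta}\le C/\theta$ uniformly in
$\lambda$.

For fixed $\lambda$ the operator $K_\theta$ is analytic in $\theta$ near
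$[0,1]$, and for imaginary $\theta$ it equals $\e^{-\theta A}K_0\e^{\theta A}$.
By continuation,
\begin{equation}\label{eq:block}
 \Pi_jK_0\Pi_l=\Pi_j\e^{\theta A}K_\theta\e^{-\theta A}\Pi_l.
\end{equation}
Taking $\theta=1/(j-l)$ if $j>l$, and $\theta=1$ otherwise, we get
\begin{equation*}
 \norm{\Pi_jK_0\Pi_l}\le
 \begin{cases}C(j-l),&j>l,\\ C\e^{j-l},&j\le l.\end{cases}
\end{equation*}
Consequently $K_0=q^{-1}R(\lambda)q^{-1}$ maps an outgoing family with exponent
$k\in\N\cup\set0$ to an outgoing family with exponent $k+2$, uniformly in
$\lambda$. By \eqref{eq:smooth} and duality, $R_0^{k+3}R(\lambda)\psi$ is then
bounded in a weighted space. The iterated resolvent equation shows that
$R(\lambda)\psi$ is bounded in some $H^2_{-s}$.

{\bf III} (boundary values). By \eqref{eq:block} and these bounds it remains,
for \ref{it:r2}, to show that $K_1$ has a weak limit as $\lambda\to0$. For
$\varphi\in L^2$ the functions $(H_1-\lambda)^{-1}q^{-1}\varphi$, where $H_1$
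now means $H_\theta$ at $\theta=1$, are bounded in the homogeneous Sobolev space
$\dot H^1$. Each weak limit point $f$ solves $H_1f=q^{-1}\varphi$. Such a
solution is unique. If $H_1f=0$, pair $\e^{\i}H_1f$ with $\chi_-(r/\Lambda)f$
and take the imaginary part. This gives
\begin{equation*}
 \int_{r<\Lambda}\abs{pf}^2\le C\int_{\Lambda<r<2\Lambda}r^{-1}\abs f\abs{pf},
\end{equation*}
which tends to zero as $\Lambda\to\infty$ by Hardy's inequality. So $f=0$.

{\bf IV} (the bound in $H^2_{-1}$). Let $E=\Re\lambda>0$. By \eqref{eq:quad},
$\norm{(H_\theta-\lambda)^{-1}}\le C/(\theta E)$. As in \eqref{eq:block} this
gives $\norm{\Pi_lR(\lambda)\Pi_l}\le C/E$. Suppose $\varphi=\Pi_l\varphi$, and
let
\begin{equation*}
 f=(H_\theta-\lambda)^{-1}\e^{-\theta(A-l)}\varphi
 =\e^{-\theta(A-l)}R(\lambda)\varphi.
\end{equation*}
By \eqref{eq:quad} again,
\begin{equation*}
 \theta E\norm f^2\le C\abs{\inp{R(\lambda)\varphi,\e^{-2\theta(A-l)}\varphi}}
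 \le CE^{-1}\norm\varphi^2.
\end{equation*}
Hence $\norm{1_{(-\infty,l+1/\theta]}(A)R(\lambda)\Pi_l}\le C\theta^{-1/2}/E$. A
dyadic summation gives $\norm{\inp{A-l}^{-1}R(\lambda)\Pi_l}\le C/E$, and
summation over $l$ gives
\begin{equation*}
 \norm{\inp A^{-1}R(\lambda)\psi}\le CE^{-1}\norm{\inp A^2\psi}.
\end{equation*}
The operator $\inp x^{-1}R_0\inp A$ is bounded by \eqref{eq:smooth}. So
\ref{it:r3} follows from the resolvent equation.\qed

\end{document}
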